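\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{re}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Finiteness of the $\theta$-invariant]{On the Finiteness of the $\theta$-invariant and Min-Oo's Conjecture up to a Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Riemannian manifold has no mean convex fill-ins of arbitrarily large scalar curvature. The bound depends only on the intrinsic geometry of one ball in the boundary, and nothing is assumed about the topology of the fill-in. Hence the $\theta$-invariant of Bartnik data is finite whenever $H\geq0$, and Min-Oo's conjecture, although false, holds up to a dimensional constant. It also follows that an embedded minimal hypersurface, stable or not, in a closed manifold with $R\geq1$ contains no large almost Euclidean ball. The sign condition is sharp: the $\theta$-invariant of the round sphere is infinite for every $H<0$.
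\end{abstract}
\maketitle

\section{Introduction}

Let $(\Sigma^{n-1},\gamma)$ be a closed Riemannian manifold and $H$ a smooth function on it. A \emph{fill-in} of the Bartnik data $(\Sigma,\gamma,H)$ is a compact Riemannian manifold $(\Omega^n,g)$ whose boundary is isometric to $(\Sigma,\gamma)$ and has outward mean curvature $H$. Motivated by questions of Gromov, Shi, Wang, Wei and Zhu \cite{SWWZ} introduced the invariant
$$\theta(\Sigma,\gamma,H)=\sup_{(\Omega,g)}\ \min_\Omega R_g,$$
where the supremum is over all fill-ins. It measures exactly which lower scalar curvature bounds the data allow. They showed that $\theta$ is non-increasing in $H$, but did not decide whether it is finite: $\theta=+\infty$ is one of the alternatives in their Theorem 1.7.

For large $H$ finiteness is now known, by work of Miao \cite{Miao2} and Shi--Wang--Wei \cite{SWW}. B\"ar \cite{Baer} and Frenck--Hanke--Hirsch \cite{FHH} bound the total mean curvature, and Zhang--Zhao \cite{ZZ} prove that small spherical caps are optimal fill-ins. None of these results bounds $\theta$ when $H$ is small.

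The basic case is $(\mathbf S^{n-1},\gamma_{std},0)$. For $n=2$, Toponogov's theorem says that the hemisphere is optimal (see \cite{HW}). Min-Oo conjectured the corresponding rigidity in all dimensions, and Brendle--Marques--Neves \cite{BMN} disproved it. Their examples give
$$\theta(\mathbf S^{n-1},\gamma_{std},0)>n(n-1)\qquad\text{for }n\geq3.$$
There are counterexamples of arbitrarily large volume \cite{CEM}. To our knowledge it was not known, even for $n=3$, whether there are counterexamples of arbitrarily large scalar curvature. We show that there are not, and that only one ball in the boundary is needed for this.

Let $\gamma_E$ denote the Euclidean metric. A \emph{$\Lambda$-regular ball of radius $r$} in $(\Sigma,\gamma)$ is a chart onto $B_r\subset\R^{n-1}$ in which
$$\Lambda^{-1}\gamma_E\leq\gamma\leq\Lambda\gamma_E,\qquad r|\partial\gamma|+r^2|\partial^2\gamma|\leq\Lambda .$$

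\begin{thm}\label{main}
For $n\geq3$ and $\Lambda\geq1$ there is a constant $C(n,\Lambda)$ with the following property. If $(\Omega^n,g)$ is compact, $\partial\Omega$ has mean curvature $H\geq0$, and $\partial\Omega$ contains a $\Lambda$-regular ball of radius $r$, then
$$\min_\Omega R_g\leq\frac{C(n,\Lambda)}{r^2}.$$
\end{thm}

The manifold $\Omega$ need not be spin or orientable. No bound is assumed on the second fundamental form of $\partial\Omega$, or on the metric of $\partial\Omega$ outside the ball.

\begin{cor}\label{theta}
For every closed $(\Sigma^{n-1},\gamma)$ with $n\geq 3$, we have $\sup_{H\geq0}\theta(\Sigma,\gamma,H)<+\infty$. In particular
$$n(n-1)<\theta(\mathbf S^{n-1},\gamma_{std},0)\leq C(n).$$
\end{cor}

The classical restrictions on minimal hypersurfaces in positive scalar curvature assume stability or an index bound. The next result assumes neither.

\begin{cor}\label{minimal}
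Let $\Sigma$ be a closed embedded minimal hypersurface of a closed manifold $N^n$, $n\geq3$, with $R\geq\sigma>0$. Then every $\Lambda$-regular ball in $\Sigma$ has radius at most $\sqrt{C(n,\Lambda)/\sigma}$. In particular, if $\Sigma$ is flat then its injectivity radius is at most $C(n)/\sqrt\sigma$, and if $\Sigma$ has constant curvature $-1$ then $\sigma\leq C(n)$.
\end{cor}

Finite covers of the Clifford torus show that embeddedness is needed. The hypothesis $H\geq0$ in Theorem \ref{main} cannot be relaxed at all.

\begin{thm}\label{sharp}
Suppose that $(\Sigma,\gamma)$ has an isometric involution without fixed points, as the round sphere does. Then $\theta(\Sigma,\gamma,H)=+\infty$ for every function $H<0$.
\end{thm}

\begin{re}
The dimension enters only through Lemma \ref{width}. For $3\leq n\leq7$ we derive that lemma from classical results. For $n\geq8$ we rely on the weighted cube inequality in the recent preprints \cite{BZ,Bi}. Our constants are not explicit. We do not know whether $r$ in Theorem \ref{main} can be replaced by the hyperspherical radius of $\partial\Omega$.
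\end{re}

The difficulty is that a fill-in may be extremely thin, as it is in Theorem \ref{sharp}. Its scalar curvature can then be converted only into a tiny mean curvature $p>0$, which contradicts nothing. We thicken it by replacing $g$ with $g+du\otimes du$, where $u$ solves a capillary problem. Reaching a definite thickness in one such step costs a multiple of $\log(1/p)$ in mean curvature, which is too much. Instead we improve $p$ to $\sqrt p$ repeatedly. Each step creates negative mean curvature only in regions where later steps do not amplify it, and the errors are summable. The iteration needs a definite flux through the fill-in. When there is no such flux, a separate argument applies. In both cases we end with a Lipschitz map onto a large cube, which positive scalar curvature forbids.

Several tools are borrowed. The curvature identity for graphs goes back to Schoen--Yau \cite{SY2}. Graph deformations have recently been used in all dimensions in \cite{WZ,OAI,Ahat}, and in particular to make functions Lipschitz while keeping a weighted curvature bound. Weights with $\tau>0$, in the notation below, appear in \cite{BW,BZ}. The boundary identity \eqref{bdry} is the graph form of the capillary stability formula (see \cite{Gromov}), and resembles the boundary term of Wang--Yau \cite{WY}. The iteration and the dichotomy are what is new here.

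Section 2 collects the basic lemmas, and Section 3 contains the proofs of the results above.

\section{Some Basic Lemmas}

Throughout, $m=n-1$ and $Q_r=[-r,r]^m$. We write $(M^n,g)$ for a compact oriented manifold with boundary $(\Sigma,\gamma)$, outward normal $\nu$ and boundary area measure $dA$. Unless stated otherwise, $C$ depends only on $n$. For $f\in C^\infty(M)$ and $0\leq\tau<1$, put
$$R^\tau_f=R+2\Delta f-(1-\tau)|\nabla f|^2,\qquad H_f=H-\partial_\nu f,$$
$$\dv_fX=\dv X-\langle\nabla f,X\rangle,$$
$$\cQ_\tau(\psi)=\int_M\Big(\frac4{1-\tau}|\nabla\psi|^2+R\psi^2\Big)+2\int_\Sigma H\psi^2 .$$

\begin{defn}
Let $V\in\R$ and $\beta\in C^\infty(\Sigma)$. We say that $(M,g)$ \emph{has bounds} $(\tau,V,\beta)$ if $\cQ_\tau(\psi)\geq V\int_M\psi^2+2\int_\Sigma\beta\psi^2$ for all $\psi$.
\end{defn}

\begin{lm}\label{weight}
$(M,g)$ has bounds $(\tau,V,\beta)$ if and only if there is $f$ with $R_f^\tau\geq V$ and $H_f\geq\beta$.
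\end{lm}

\begin{proof}
Given $f$, multiply by $\psi^2$, integrate by parts and complete the square. Conversely, let $\psi_0>0$ be the first eigenfunction of $\cQ_\tau(\psi)-2\int_\Sigma\beta\psi^2$ and take $f=-\frac2{1-\tau}\log\psi_0$.
\end{proof}

For a function $u$ put $W=\sqrt{1+|\nabla u|^2}$ and $X=X(u)=\nabla u/W$. We use the capillary problem
\begin{equation}\label{cap}
-\dv_fX=h(u)\ \text{ in }M,\qquad \langle X,\nu\rangle=\cos\Theta(x,u)\ \text{ on }\Sigma .
\end{equation}
Here $h(s)=h_0-\varepsilon s$ with $\varepsilon>0$. The function $\Theta(x,s)$ is smooth and non-decreasing in $s$, with values in $[\delta,\pi-\delta]$ for some $\delta>0$. We need two standard facts \cite{Kor,Lie,LW}. (The weight can be removed by passing to invariant solutions on $M\times\mathbf S^1$ with the metric $g+e^{-2f}d\phi^2$.)
\begin{enumerate}
\item[(a)] The comparison principle holds. If $a\leq b$ are constants with $h(a)\geq0\geq h(b)$ and $\Theta(\cdot,a)\leq\frac\pi2\leq\Theta(\cdot,b)$, then \eqref{cap} has a unique smooth solution, and $a\leq u\leq b$.
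\item[(b)] The a priori estimates are local. On a ball or boundary half-ball, bounds for $|u|$, $\delta^{-1}$ and the data in $C^\infty$ give bounds for all derivatives of $u$ on a smaller concentric one.
\end{enumerate}

\begin{lm}\label{graph}
Let $u$ solve \eqref{cap} and let $\tau\leq\frac1{n+1}$. Put
$$g'=g+du\otimes du,\qquad f'=f+\log W,\qquad\tau'=\frac\tau{1-\tau},\qquad\vartheta=\Theta(x,u).$$
Then $|du|_{g'}<1$, $e^{-f'}dV_{g'}=e^{-f}dV_g$ and $R^{\tau'}_{f'}(g')\geq R_f^\tau(g)$. The new weighted mean curvature $H'$ satisfies
\begin{equation}\label{bdry}
\sin\vartheta\,H'=H_f+h\cos\vartheta+\frac{\langle\nabla^\Sigma u,\nabla^\Sigma\vartheta\rangle}{\sqrt{1+|\nabla^\Sigma u|^2}}
\geq H_f+h\cos\vartheta-\frac{|\nabla_x\Theta|^2}{4\,\partial_s\Theta}.
\end{equation}
The last term is read as $0$ where $\nabla_x\Theta=0$.
\end{lm}

\begin{proof}
View $(M,g')$ as the graph $G\subset M\times\R$, with upward normal $N$, second fundamental form $A$ and mean curvature $H_G=-\dv X$. The equation says that $H_G-\partial_Nf=h$. With $\ric_f=\ric+\nabla^2f$, the Gauss equation gives
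$$R^0_f(G)=R_f^0-2\ric_f(N,N)+h^2-|A|^2 .$$
Vertical translations preserve $H_G-\partial_Nf$, so $\varphi=1/W$ satisfies
$$-\Delta^G_f\varphi-\big(|A|^2+\ric_f(N,N)\big)\varphi=\varepsilon|\nabla^Gu|^2\geq0 .$$
Since $f'=f-\log\varphi$, we get
\begin{align*}
R^0_{f'}(G)&=R^0_f(G)-2\varphi^{-1}\Delta_f^G\varphi+|\nabla^G\log\varphi|^2\\
&\geq R^0_f+h^2+|A|^2+|\nabla^G\log\varphi|^2 .
\end{align*}
The interior estimate now follows from
$$|\nabla^G\log\varphi|^2+\tau'|\nabla^Gf'|^2\geq\tau|\nabla^Gf|^2,\qquad h^2+|A|^2\geq h^2+\frac{H_G^2}n\geq\frac{(\partial_Nf)^2}{n+1}.$$

Extend $\nu$ along normal geodesics, and extend $\vartheta$ by $\cos\vartheta=\langle X,\nu\rangle$. Since $g'^{-1}=g^{-1}-X\otimes X$, the $g'$-unit normal is $(\nu-\cos\vartheta\,X)/\sin\vartheta$. The weighted measures agree, so
$$H'=\dv_f\frac{\nu-\cos\vartheta\,X}{\sin\vartheta}=\frac{H_f+h\cos\vartheta}{\sin\vartheta}+\frac{\langle X^\top,\nabla^\Sigma\vartheta\rangle}{\sin^2\vartheta}.$$
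As $\sin\vartheta=\sqrt{1+|\nabla^\Sigma u|^2}/W$, this is the equality in \eqref{bdry}. For the inequality, insert $\nabla^\Sigma\vartheta=\partial_s\Theta\,\nabla^\Sigma u+\nabla_x\Theta$ and complete the square.
\end{proof}

We call the passage from $(g,f,\tau)$ to $(g',f',\tau')$ a \emph{graph step}. On an open subset of $\Sigma$ where $\Theta\equiv\pi/2$, it leaves $H_f$ unchanged. Let $\rho$ denote the distance to $\Sigma$.

\begin{lm}\label{barrier}
Let $u$ solve \eqref{cap} with $a\leq u\leq b$, and let $F\in C^\infty(\Sigma)$. Suppose that at each $x$ with $F(x)>a$,
$$H_f(x)+h(\max F)\geq c>0,\qquad \Theta(x,s)=\delta\ \text{ for }s\leq F(x).$$
There is $K$, depending on $g,f,h,a,b,c$ and $\|F\|_{C^2}$ but not on $\Theta$, such that the following holds if $\delta<1/K$. We have $u\geq F$ on $\Sigma$, and $u\geq F(x)-K\rho$ for $\rho\leq1/K$ on the normal geodesic from each such $x$.
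\end{lm}

The lemma applied to $-u$ gives the corresponding upper bound.

\begin{proof}
Let $j=\min\{0,\min_\Sigma(u-F)\}$ and let $F(x_0)>a$. Extend $F$ to be constant on normal geodesics. Put $\varrho=\rho+\operatorname{dist}(\cdot,x_0)^4$ and $v=F+j-K'\varrho$. As $K'\to\infty$, $\dv_fX(v)$ converges uniformly near $x_0$ to $-\dv_f(\nabla\varrho/|\nabla\varrho|)$, which equals $H_f(x_0)$ at $x_0$. So for small $r$ and large $K'$, the function $v$ is a subsolution on $\{\varrho\leq r\}$ and lies below $u$ on the boundary of this set. Hence $v\leq u$ there.

If $j<0$, choose $x_0$ where the minimum is attained. Then $\vartheta(x_0)=\delta$. Also $u(x_0)=v(x_0)$, so $\cot\vartheta(x_0)\leq\partial_\nu u(x_0)\leq K'$. This is impossible for small $\delta$. So $j=0$, and both assertions follow.
\end{proof}

Given a smooth function $\ell>0$ on $\Sigma$, we may attach to $M$ the \emph{collar} $P=\{(x,t):0\leq t\leq\ell(x)\}$ with the metric $dt^2+\gamma$. We identify its top with $\Sigma$ by projection.

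\begin{lm}\label{collar}
The metric on $M\cup P$ can be smoothed, with an arbitrarily small $C^0$ change, in an arbitrarily thin layer around $\{t=0\}$. Up to an error $o(1)\|\psi\|^2_{H^1}$, the form $\cQ_\tau$ of the result is
$$\cQ_\tau(\psi|_M)+\int_P\Big(\frac4{1-\tau}|\nabla\psi|^2+R_\gamma\psi^2\Big)+2\int_{\rm top}H_{\rm top}\psi^2 .$$
If $H\geq0$, the scalar curvature in the layer is bounded below independently of the thickness of the layer.
\end{lm}

\begin{proof}
Use Miao's mollification \cite[\S3]{Miao1}. It gives metrics $dt^2+\gamma_t$ with bounded first derivatives. Their scalar curvature in the layer is $O(1)+2H(x)\phi(t)$, where $\phi\geq0$ is an approximate identity.
\end{proof}

The next lemma is a non-sharp weighted form of Gromov's cube inequality \cite{Gromov}.

\begin{lm}\label{width}
There are dimensional constants $D\geq1$ and $0<\tau_n\leq\frac1{n+1}$ with the following property. Suppose $R^\tau_f\geq1$ on $M$ for some $\tau\leq\tau_n$. Let $U:M\to\R^n$ be smooth with $1$-Lipschitz components, and suppose that $U(\Sigma)$ misses $(-D,D)^n$. Then $U$ has degree zero over this cube.
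\end{lm}

\begin{proof}
For $n\geq8$ this follows from the weighted cube inequality; see \cite[Theorem B]{BZ} and \cite{Bi}. Let $n\leq7$, take $\tau_n=\frac1{n+1}$, and suppose that the degree is not zero.

Fix an embedded band $\mathbf T^{m}\times[-1,1]\subset(-1,1)^n$, dilate it by $D$, and pull it back by $U$. The band coordinate $\varrho$ satisfies $|\nabla\varrho|\leq C/D$. For large $D$, the function $h=-\tan(\pi\varrho/2)$ satisfies $1+\frac12h^2-2|\nabla h|>0$. There is a smooth stable $\mu$-bubble $Y$ with weight $e^{-f}$ and $H_Y-\partial_Nf=h$, homologous to a level set of $\varrho$ \cite{Gromov,CL}.

Repeat the first computation in Lemma \ref{graph}, with $\varphi$ the first eigenfunction of the stability operator. Using $\frac12h^2+H_Y^2/m\geq(\partial_Nf)^2/(n+1)$, we get
$$R^{\tau'}_{f-\log\varphi}(Y)\geq1+\tfrac12h^2-2|\nabla h|>0 .$$
So $-\frac{4n}{n-1}\Delta+R_Y$ is a positive operator, and $Y$ carries a metric of positive scalar curvature. (Use a conformal change if $m\geq3$, and Gauss--Bonnet if $m=2$.) But $Y$ maps to $\mathbf T^m$ with nonzero degree, contradicting \cite{SY1}.
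\end{proof}

Put $D'=D+2$. For the coordinates $y$ below, $|y|$ denotes the maximum norm.

\begin{lm}\label{test}
Suppose $R^\tau_f\geq1$ with $\tau\leq\tau_n$, and let $\{|y|\leq8\}$ be a coordinate cube in $\Sigma$. Then there are no smooth $1$-Lipschitz functions $u_0,\dots,u_m$ on $M$ whose boundary values satisfy
\begin{equation}\label{track}
\begin{gathered}
|u_i-D'y_i|\leq2\ \text{ on }\{|y|\leq4\}\quad(1\leq i\leq m),\\
u_0\leq-D\ \text{ on }\{|y|\leq1\},\qquad u_0\geq D\ \text{ on }\Sigma\setminus\{|y|<2\}.
\end{gathered}
\end{equation}
\end{lm}

\begin{proof}
The map $U=(u_0,\dots,u_m)$ sends $\Sigma$ outside $(-D,D)^n$. The image meets the negative $u_0$-axis only at points of $\{|y|<1\}$. On that cube $u_0<0$, and $(u_1,\dots,u_m)$ has degree one about $0$. So $U$ has degree $\pm1$, contradicting Lemma \ref{width}.
\end{proof}

\section{Proof of Main Theorems}

\subsection{Two non-existence results}

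In this subsection $\Sigma$ contains a coordinate cube $Q_L$, and $y=8x/L$. Fix a cutoff $\chi(y)$ that equals $1$ on $\{|y|\leq5\}$ and is supported in $\{|y|<7\}$. Fix $F_0(y)\in[-D',D']$ that equals $-D'$ on $\{|y|\leq\frac32\}$ and $D'$ outside $\{|y|<2\}$. For $\delta\leq\pi/6$, let $T_\delta$ be a smooth function with
$$T_\delta(-z)=\pi-T_\delta(z),\qquad0\leq T_\delta'\leq1,\qquad T_\delta'(0)>0,\qquad T_\delta=\delta\text{ on }(-\infty,-2].$$
We construct $u_1,\dots,u_m$ by successive graph steps with
\begin{equation}\label{stepi}
h(s)=-\varepsilon s,\qquad\Theta=T_\delta\big(\chi^2(s-D'y_i)\big).
\end{equation}
Then $|u_i|\leq8D'$. If $\gamma\geq\frac12\gamma_E$ on $Q_L$, formula \eqref{bdry} gives
\begin{equation}\label{loss}
\sin\vartheta\,H'\geq H_f-C(\varepsilon+L^{-2})\ \text{ on }Q_L,\qquad H'=H_f\ \text{ elsewhere}.
\end{equation}
We then construct $u_0$ by a last graph step with
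\begin{equation}\label{step0}
h(s)=h_0\Big(1-\frac s{4D'}\Big),\qquad\Theta=T_\delta(s-F_0),
\end{equation}
where $h_0>0$. Then $-D'\leq u_0\leq4D'$. All the $u_i$ are $1$-Lipschitz in the final metric. If $\tau\leq\tau_n/2$ initially, then $\tau\leq\tau_n$ at the end.

\begin{pro}\label{large}
For each $b>0$ there is $L(b)$ such that no $(M,g)$ has all the following properties:
\begin{itemize}
\item $\Sigma\supset Q_L$ with $L\geq L(b)$, and $\gamma\geq\frac12\gamma_E$ on $Q_L$;
\item $(M,g)$ has bounds $(\tau_n/2,1,\beta)$;
\item $\beta\geq b$ on $Q_L$, and $\beta\geq-b/8$ on $\Sigma$.
\end{itemize}
\end{pro}

\begin{proof}
Take $f$ from Lemma \ref{weight} and perform the steps \eqref{stepi}. For large $L$ and small $\varepsilon$, \eqref{loss} shows that $H_f\geq b/2$ on $Q_L$ and $H_f\geq-b/8$ on $\Sigma$ throughout, whatever $\delta$ is. In the $i$-th step, apply Lemma \ref{barrier} to a function $F\leq D'y_i-2$ that equals $D'y_i-2$ on $\{|y|\leq4\}$ and is below $-8D'$ outside $\{|y|<5\}$. Argue in the same way from above. For small $\delta$ this gives the first line of \eqref{track}.

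Now perform \eqref{step0} with $h_0=b/4$. Since $H_f+h(D')>0$ on all of $\Sigma$, Lemma \ref{barrier} gives $u_0\geq F_0-2$ on $\Sigma$. Since $H_f-h(-D')>0$ on $Q_L$, the upper version of the lemma, with $F$ large outside $\{|y|<\frac32\}$, gives $u_0\leq-D$ on $\{|y|\leq1\}$. This contradicts Lemma \ref{test}.
\end{proof}

For a compact $(\Omega,g)$ with boundary $\Sigma$ and $\phi\in L^1(\Sigma)$, define
$$\mathcal N(\phi)=\inf\Big\{\int_\Omega(|\nabla v|+|v|)+\int_\Sigma|v-\phi|\ :\ v\text{ Lipschitz}\Big\}.$$
This is a seminorm, and $\mathcal N(\phi)\leq\|\phi\|_{L^1}$.

\begin{pro}\label{collapse}
There is no sequence of compact oriented $(\Omega_k,g_k)$ with $R\geq2$ and $H\geq0$ such that $\partial\Omega_k\supset Q_{L_k}$, $L_k\to\infty$, $\|\gamma_k-\gamma_E\|_{C^2(Q_{L_k})}\to0$, and
\begin{equation}\label{cheap}
\sup_{x\in Q_{L_k/2}}\mathcal N_k\big(\phi(\cdot-x)\big)\to0\qquad\text{for every }\phi\in C_c(\R^m).
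\end{equation}
\end{pro}

\begin{proof}
\emph{Step 1: A flat collar.}
Let $\ell>0$ be a small dimensional constant. Let $\zeta(y)$ be a cutoff that equals $1$ on $\{|y|\leq6\}$ and is supported in $\{|y|<8\}$. Attach a collar of height $t_k+\ell\zeta$ with the metric
$$dt^2+\gamma_k+\xi(t/s_k)\,\zeta\,(\gamma_E-\gamma_k).$$
Here $\xi=0$ on $[0,\frac12]$, $\xi=1$ on $[1,\infty)$, and $s_k\to0$ so slowly that the curvature over $Q_{L_k}$ tends to $0$. Smooth the result within $\{|t|<t_k\}$ by Lemma \ref{collar}, and call it $M_k$.

Let $f=f_k(t)$ vanish for $t\leq-2t_k$, and on the rest of $\Omega_k$. Choose it with $0\leq f_k''\leq A_k$, with $f_k''=A_k$ on $[-t_k,t_k]$, $f_k''\geq2$ for $t\geq t_k$, and $f_k''=2$ for $t\geq2t_k$. Take $A_k$ large in terms of $g_k$, and then $t_k$ very small. Then
$$R^0_f\geq1\ \text{ on }M_k,\qquad H_f\geq-2\ell-o(1)\ \text{ on }\partial M_k.$$
Around any $x_k\in Q_{L_k/2}$, the metric and the weight converge smoothly, on compact subsets of $\R^m\times(0,\ell]$, to the Euclidean metric and to $t^2$. We call this \emph{flat convergence}.

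\emph{Step 2: The graph steps.}
Perform the steps \eqref{stepi} with $\delta=\pi/6$ and $\varepsilon=1/k$. By \eqref{loss}, we have $H_f\geq-h_0/2$ afterwards, where $h_0=2^{m+3}\ell$. Then perform \eqref{step0}, but with $T_\delta$ replaced by $T_{\pi/6}$ on $\{|y|\leq\frac54\}$, using a convex interpolation over $\{\frac54\leq|y|\leq\frac32\}$. For small $\delta$, depending on $k$, Lemma \ref{barrier} gives $u_0\geq F_0-2$ on $\partial M_k$.

Consider one of these steps, and assume that flat convergence holds before it. For $i\geq1$, let $x_k\in Q_{L_k/2}$ and $w_k=u_i-D'y_i(x_k)$. For $i=0$, let $|y(x_k)|\leq1$ and $w_k=u_0+D'$. In both cases $|w_k|\leq K:=16D'$. Translate $x_k$ to the origin. By (b), a subsequence of $w_k$ converges locally smoothly to a function $w$ on $\R^m\times(0,\ell]$.

We claim that $w=0$ if $i\geq1$, and that $w(0,\ell)\leq1$ if $i=0$. The first assertion shows that flat convergence persists to the next step. Since the $x_k$ are arbitrary, the claim gives \eqref{track} for large $k$, contradicting Lemma \ref{test}.

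\emph{Step 3: Proof of the claim.}
Put
$$v=a+\kappa\big(\sqrt{1+|x|^2}-2mt^2\big).$$
If $i=0$, take $a=\frac12$ and $\kappa=2h_0$. If $i\geq1$, take any $a>0$ and any sufficiently small $\kappa>0$. Then $|h(u_i)|\leq\kappa$ for large $k$. Since $\ell$ and $\kappa$ are small, in the limit geometry we have
\begin{equation}\label{super}
-\dv_fX(v)\geq\tfrac32\kappa,\qquad\langle X(v),\partial_t\rangle\geq\cos T_{\pi/6}(v)\ \text{ on }\{t=\ell\},
\end{equation}
and $\partial_tv\leq0$.

The function $\phi=(K-v)_+$ has compact support. By \eqref{cheap}, there are Lipschitz functions $\phi_k$ on $M_k$ that equal $\phi$ for $t\geq t_k$ and satisfy, for each fixed $t_1>0$,
$$\int_{M_k\setminus\{t\geq t_1\}}\big(|\nabla\phi_k|+|\phi_k|\big)e^{-f}\leq C't_1+o(1).$$
Here $C'$ is independent of $t_1$. This estimate survives graph steps, since they increase the metric and preserve the weighted measure.

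Test \eqref{cap} with $\psi_k=(w_k-K+\phi_k)_+$. Everywhere we have $\psi_k\leq|\phi_k|$ and $\langle X,\nabla\psi_k\rangle\geq-|\nabla\phi_k|$. Use these bounds outside $\{t\geq t_1\}$ and let $k\to\infty$. With $\psi=(w-v)_+$, and all integrals weighted, we obtain
$$\int_{t\geq t_1}\big(\langle X(w),\nabla\psi\rangle-\kappa\psi\big)\leq\int_{t=\ell}\psi\cos T_{\pi/6}(w)+C't_1 .$$
On the other hand, \eqref{super} gives
$$\int_{t\geq t_1}\big(\langle X(v),\nabla\psi\rangle-\tfrac32\kappa\psi\big)\geq\int_{t=\ell}\psi\cos T_{\pi/6}(v).$$
Subtract, and use the monotonicity of $X$ and of $T_{\pi/6}$. This gives $\frac\kappa2\int_{t\geq t_1}\psi\leq C't_1$. Letting $t_1\to0$, we get $w\leq v$. This proves the claim for $i=0$. For $i\geq1$, let $\kappa\to0$ and then $a\to0$ to get $w\leq0$, and apply the same argument to $-w$.
\end{proof}

\subsection{Raising the mean curvature}

In this subsection we fix a closed manifold $(\Sigma,\gamma_0)$ containing a coordinate cube $Q_L$, numbers $c_0,\lambda\in(0,1)$, and smooth functions $\omega$ and $\varsigma$ on $\Sigma$, such that:
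\begin{itemize}
\item $\|\gamma_0-\gamma_E\|_{C^1(Q_L)}<\frac1{10n}$ and $|\omega|\leq1$;
\item $\omega\geq0$ on $Q_L$, and $\omega$ has average at least $c_0$ on every cube in $Q_L$ whose side lies in $[\lambda,2\lambda]$;
\item $|\nabla\varsigma|\leq1$, $\varsigma=0$ on $Q_L\cup\supp\omega^+$, and $\varsigma=L$ on $\supp\omega^-$.
\end{itemize}
Put $\mu=\omega\,dA_{\gamma_0}=\mu^+-\mu^-$ and $S_r=\{\varsigma\geq r\}$. One should think of $\mu$ as the boundary flux of a bounded vector field, with a source on $Q_L$ and with its sinks in $S_L$.

\begin{defn}
A manifold $(M,g)$ with boundary $\Sigma$ belongs to $\cS(r,\tau,V,p,\eta)$ if:
\begin{enumerate}
\item[(i)] $\gamma\geq\gamma_0$, and $\|\gamma-\gamma_E\|_{C^1(Q_{L-r})}<\frac1{10n}$;
\item[(ii)] for some $\kappa\in[1,2)$ and all Lipschitz $\phi$,
$$\int_\Sigma\phi\,d\mu\leq\kappa\int_M(|\nabla\phi|+|\phi|);$$
\item[(iii)] $(M,g)$ has bounds $(\tau,V,\beta)$, where $\beta\geq-\eta$ on $\Sigma$, $\beta\geq p$ on $Q_{L-r}$, and $\beta>0$ and $\beta\,dA\geq p\mu^-$ on $S_r$.
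\end{enumerate}
\end{defn}

The next proposition is the main step. Its gain is independent of $p$, while its loss depends on $p$ only logarithmically.

\begin{pro}\label{improve}
There are positive constants $c_1,\lambda_0,d_0$, depending only on $n$ and $c_0$, with the following property. Let $\lambda\leq\lambda_0$, and let $(M,g)\in\cS(r,\tau,V,p,\eta)$ with $r\geq1$, $\tau\leq\frac1{n+1}$, $V\leq2$ and $0<p\leq\frac1{10}$. Let $0<d\leq d_0$ and $w>0$ satisfy
$$r+5w\leq\frac L2,\qquad E:=\frac{Cd\log(1/p)}{w^2}\leq\frac12 .$$
Then there is a manifold in
$$\cS\big(r+5w,\ 2\tau+d,\ V-9d,\ c_1d^3,\ \eta+C(E+d^3+\lambda^2d^2)\big)$$
for which moreover $\beta\geq c_1d^2$ on $Q_{L-r-5w}$.
\end{pro}

\begin{proof}
Write $K_j=Q_{L-r-jw}$, and take $f$ from Lemma \ref{weight}.

\emph{Step 1: Stretching.}
Put $z_0=4\log(1/p)$. For any small $\delta$ there are smooth functions $\Theta_\pm$, with $\Theta_\pm-\frac\pi2$ odd, such that
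\begin{gather*}
0\leq\Theta_+'\leq\sin\Theta_++p,\qquad\Theta_+=\delta\ \text{ on }(-\infty,-z_0],\\
0\leq\Theta_-'\leq\sin\Theta_-,\qquad\Theta_-=\pi-p\ \text{ on }[z_0,\infty),
\end{gather*}
and such that $\Theta_+'>0$ wherever $\delta<\Theta_+<\pi-\delta$.

Let $\chi_+$ be a cutoff supported in the interior of $K_0$ and equal to $1$ on $K_1$. Let $\chi_-$ be a cutoff supported in the interior of $S_r$ and equal to $1$ on $S_{r+w}$. Let $a_0=\sqrt{d/z_0}$, and let $a:\Sigma\to[0,a_0]$ be smooth, equal to $0$ on $K_2$ and to $a_0$ outside $K_1$. We can arrange that $|\nabla\chi_\pm|\leq C/w$ and $|\nabla a|\leq Ca_0/w$. For $0<e<1$, set
$$\Theta(x,s)=\begin{cases}\Theta_+\big(\chi_+^2(s-d)/(a^2+e)\big)&\text{on }K_0,\\ \Theta_-\big(4\chi_-^2s/a_0^2\big)&\text{on }S_r,\\ \pi/2&\text{elsewhere.}\end{cases}$$
Take $h(s)=-\varepsilon s$, with $\varepsilon d\leq\frac12\min_{K_0\cup S_r}\beta$. Let $u=u_e$ solve \eqref{cap}. Then $0\leq u\leq d$.

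On each of $K_0$ and $S_r$, the angle has the form $\Theta_\pm(k(x)^2(s-s_0))$ with $s_0$ constant. So the last term in \eqref{bdry} is $\Theta_\pm'(u-s_0)^2|\nabla k|^2$. We claim that it is at most $E\,\Theta'_\pm$. Outside $K_1$, we have $(u-s_0)^2|\nabla k|^2\leq Cd^2/(a_0w)^2=Cdz_0/w^2$. On $K_1$, the condition $\Theta_+'\neq0$ forces $|u-d|\leq z_0(a^2+e)$, and hence
$$(u-d)^2|\nabla k|^2\leq z_0^2|\nabla a|^2\leq Cdz_0/w^2 .$$
This proves the claim. On $K_0$ we have $\beta-\varepsilon d\geq pE$. Therefore \eqref{bdry} gives
\begin{equation}\label{Hprime}
H'\geq-\eta-E\ \text{ on }\Sigma,\qquad H'\geq\frac\beta{2\sin\vartheta}>0\ \text{ on }K_2\cup S_{r+w}.
\end{equation}
These bounds do not depend on $\delta$ or $e$. Property (ii) is preserved, because $|\nabla\phi|_{g'}\,dV_{g'}\geq|\nabla\phi|_g\,dV_g$ and $dV_{g'}\geq dV_g$.

\emph{Step 2: The boundary metric on $K_3$ barely changes.}
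In this step constants may depend on everything except $e$. Apply Lemma \ref{barrier} with $F=d-z_0(a^2+e)$, which is negative outside $K_1$. Fix $\delta$ small, independently of $e$. We obtain
\begin{equation}\label{pinch}
\begin{gathered}
d-u_e\leq z_0(a^2+e)\ \text{ on }\Sigma,\\
d-u_e\leq z_0e+K\rho\ \text{ on the normal geodesics from }K_2 .
\end{gathered}
\end{equation}
Let $e'<e$. Then $u_e$ is a subsolution of the problem with parameter $e'$. The first inequality in \eqref{pinch} shows that $u_e+z_0(e-e')$ is a supersolution. Hence $u_e$ converges uniformly to a function $\bar u$ as $e\to0$, and
$$q:=\frac{u_e-\bar u}e\in[-z_0,0].$$
Apply (b) to $u_e-d$ after rescaling by the factor $\rho+e$. Using \eqref{pinch}, we find that near any compact subset of the interior of $K_2$,
\begin{equation}\label{scaled}
|\nabla^ju_e|\leq C_j(\rho+e)^{1-j}\qquad(j\geq1).
\end{equation}
So $\bar u$ is a Lipschitz solution of the equation there, and it equals $d$ on $\Sigma$. It is therefore smooth up to the interior of $K_2$.

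For a vector $P$ at $x\in\Sigma$, let $\alpha(x,P)=\arccos\big(\langle P,\nu\rangle/\sqrt{1+|P|^2}\big)$. This function is decreasing in the normal component of $P$. By \eqref{pinch}, $\delta<\alpha(x,\nabla\bar u)\leq\frac\pi2$ on $K_2$. So the equation $\Theta_+(Y)=\alpha(x,\nabla\bar u)$ defines a smooth function $Y$, with $\Theta_+'(Y)>0$.

Subtract the equations of $u_e$ and $\bar u$, written in non-divergence form. Then $q$ satisfies a uniformly elliptic linear equation $\mathcal Lq=O(1)$ with bounded coefficients, and
$$\Theta_+(q)=\alpha(x,\nabla\bar u+e\nabla q)\qquad\text{on }K_2 .$$
In Fermi coordinates $(x,\rho)$ around an interior point $x_0$ of $K_2$, put
$$B=Y(x)+A_2\big(|x-x_0|^2+\rho-A_1\rho^2\big)+A_3e .$$
Choose $A_1$ large, then a small half-cylinder around $x_0$, and then $A_2$ large. Then $\mathcal LB<\mathcal Lq$ in the half-cylinder, and $B\geq q$ on the part of its boundary not contained in $\Sigma$. At a positive maximum of $q-B$ on $\Sigma$ we would have
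$$\Theta_+(q)\leq\alpha(x,\nabla\bar u+e\nabla B)\leq\Theta_+(Y)+CA_2e .$$
This gives $q\leq Y+CA_2e$, which is impossible for large $A_3$ and small $e$. Thus $q(x_0)\leq Y(x_0)+A_3e$. The lower bound is proved in the same way.

Consequently $|u_e-d-eY|\leq Ce^2$ on a neighborhood of $K_3$ in $\Sigma$. Interpolating with \eqref{scaled} for $j=4$, we get
$$|\nabla^\Sigma u_e|\leq Ce^{3/4},\qquad|(\nabla^\Sigma)^2u_e|\leq Ce^{-1/2}\qquad\text{on }K_3 .$$
Hence $du_e\otimes du_e|_\Sigma\to0$ in $C^1(K_3)$. Fix $e$ so small that the $C^1$ bound in (i) holds for $g'$ on $K_3$, and $u\geq3d/4$ on $K_3$.

\emph{Step 3: Converting scalar curvature into mean curvature.}
From now on we work in $g'$, with boundary area measure $dA'\geq dA$. Put
$$G=\Big(u-\frac d2\Big)_+-d\Big(\frac d2-u\Big)_+ .$$
Then $|G|\leq d/2$ and $|\nabla G|\leq1$. Applying (ii) to $G\psi^2$ gives
$$\int_\Sigma G\psi^2\,d\mu\leq4\int_M\psi^2+d^2\int_M|\nabla\psi|^2 .$$
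Multiply this by $2d$, and combine it with Lemmas \ref{weight} and \ref{graph}. We obtain
\begin{equation}\label{beta1}
\cQ_{2\tau+d/2}(\psi)\geq(V-8d)\int_M\psi^2+2\int_\Sigma\beta_1\psi^2\,dA',
\end{equation}
where $\beta_1\,dA'=H'\,dA'+d\cdot G\,\mu$. We claim that
\begin{equation}\label{three}
\begin{gathered}
\beta_1\geq-\eta-E-d^3\ \text{ on }\Sigma,\qquad\beta_1\,dA'\geq\tfrac14d^2\mu\ \text{ on }K_3,\\
\beta_1>0\ \text{ and }\ \beta_1\,dA'\geq\tfrac14d^3\mu^-\ \text{ on }S_{r+w}.
\end{gathered}
\end{equation}
Outside $S_{r+w}$ we have $\mu\geq0$ and $G\geq-d^2$, and on $K_3$ we have $G\geq d/4$. Together with \eqref{Hprime}, this proves the claim outside $S_{r+w}$.

On $S_{r+w}$ we have $\mu=-\mu^-$. Where $u\leq d/4$, we have $G\leq-d^2/4$, and the claim follows. Where $u>d/4$, we have $\sin\vartheta\leq p$. Then \eqref{Hprime} and (iii) give $H'\,dA'\geq\frac12\mu^-$, which outweighs $d\cdot G\,\mu\geq-\frac12d^2\mu^-$. This proves \eqref{three}.

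\emph{Step 4: Spreading the gain.}
The measure $\mu$ may vanish on part of $K_3$, so we average it with a collar. Put $\ell=\lambda^2d^2$. Let $\zeta$ be a cutoff supported in the interior of $K_3$ and equal to $1$ on $K_4$, with $|\nabla^j\zeta|\leq Cw^{-j}$ for $j\leq2$. Attach the collar $P$ of height $t_0+\ell\zeta$, where $t_0<\ell$ is very small. In view of \eqref{beta1} and Lemma \ref{collar}, we look for a function $\beta_2$ with
\begin{equation}\label{goal}
2\int_{t=0}\beta_1\psi^2+\int_P\big(4|\nabla\psi|^2+(R_{\gamma'}-2)\psi^2\big)+2\int_{\rm top}H_{\rm top}\psi^2\geq2\int_{\rm top}\beta_2\psi^2 .
\end{equation}

Since $\gamma'$ is $C^1$-close to $\gamma_E$ on $K_3$, the coordinate formula for scalar curvature gives $R_{\gamma'}=\dv J+O(1)$ there, with $|J|\leq C$. Cut $J$ off outside $\supp\zeta$ and integrate by parts on $P$. This costs $\int_P|\nabla\psi|^2$, and a term of size $C\ell/w$ on the part of the top where $\nabla\zeta\neq0$. The remaining coefficient of $\psi^2$ in $P$ is at least $-C$ over $\supp\zeta$, and elsewhere it is bounded independently of $t_0$. Moreover $|H_{\rm top}|\leq C\ell(1+w^{-2})$, and $H_{\rm top}=0$ where $\zeta$ is locally constant. We now treat three regions separately.

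Tile $K_4$ by cubes $Q$ whose sides lie in $[\lambda,2\lambda]$, and let $P_Q$ be the column over $Q$. The Poincar\'e inequality on the slices, the lower bound on the averages of $\omega$, and integration in $t$ give
$$\int_{\rm top}\psi^2+\frac1\ell\int_{P_Q}\psi^2\leq\frac C{c_0}\Big(\int_Q\psi(\cdot,0)^2\,d\mu+\frac{\lambda^2}\ell\int_{P_Q}|\nabla\psi|^2\Big).$$
Multiply this by $2c_1d^2$, where $c_1=\min\{\frac18,\frac{c_0}{4C}\}$, and use \eqref{three}. The bulk term gained is $2c_1\lambda^{-2}\int_{P_Q}\psi^2$. It absorbs $-C\int_{P_Q}\psi^2$ when $\lambda\leq\lambda_0$. So we can take $\beta_2=c_1d^2$ on $K_4$.

Over $\supp\zeta\setminus K_4$, discard $\beta_1\geq0$ and use, on each vertical segment,
$$\int\psi^2\,dt\leq4\ell\,\psi_{\rm top}^2+8\ell^2\int|\partial_t\psi|^2\,dt .$$
This allows $\beta_2=-C\ell(1+w^{-2})\geq-C(\lambda^2d^2+E)$.

Over the rest of $\Sigma$ the height is $t_0$. Integration in $t$ allows $\beta_2=\beta_1-o(1)$ as $t_0\to0$, at the cost of $\int|\partial_t\psi|^2$. This proves \eqref{goal}.

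Finally, smooth the metric by Lemma \ref{collar}. Absorb the error by raising $\tau$ by $d/2$ and lowering $V$ by $d$. By \eqref{three}, there is a smooth $\beta\leq\beta_2$ with the properties required in (iii), and with $\beta\geq c_1d^2$ on $K_5$. The new boundary metric is $\gamma'+\ell^2d\zeta\otimes d\zeta$, so (i) holds. Since $|\mu|\leq dA'$, moving $\int\phi\,d\mu$ from the bottom of the collar to the top costs at most $\int_P|\partial_t\phi|$. The smoothing changes $\kappa$ arbitrarily little. So (ii) holds.
\end{proof}

\begin{pro}\label{flux}
For each $c_0\in(0,1)$ there are $\lambda$ and $L$ such that no data $(\Sigma,\gamma_0,\omega,\varsigma)$ as above bound a compact oriented $(\Omega,g)$ that induces $\gamma_0$ and satisfies $R\geq3$, $H\geq0$ and \emph{(ii)}.
\end{pro}

\begin{proof}
Choose the constants in the following order.
\begin{enumerate}
\item Choose $\lambda\leq\lambda_0$ and $d_*\leq\min\{d_0,\tau_n/4,1/18\}$ with $C(d_*+\lambda^2)\leq c_1/32$. Put $b=c_1d_*^2$.
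\item Choose $p_*>0$ very small in terms of these.
\item Choose $w_*$ so large that the value $E_*$ of $E$ for $(d_*,p_*,w_*)$ satisfies $E_*\leq\frac12$ and $CE_*\leq b/32$.
\item Choose $L\geq\max\{4+10w_*,\,2L(b)\}$.
\end{enumerate}
Suppose that $(\Omega,g)$ exists. Put $p_j=p_*^{2^{J-j}}$ for $0\leq j\leq J$. By the trace inequality on $\Omega$, if $J$ is large enough then $(\Omega,g)\in\cS(1,p_0^{1/8},2,p_0,0)$, with $\beta=p_0$. Only $J$ depends on $\Omega$.

Apply Proposition \ref{improve} for $j=0,\dots,J-1$, with $p=p_j$, $d=p_j^{1/8}$ and $w=p_j^{1/32}$. Since $p_*$ is small, we have
$$c_1d^3\geq p_{j+1},\qquad3p_j^{1/8}\leq p_{j+1}^{1/8},\qquad E\leq p_j^{1/32}.$$
So the bound $\tau\leq p_j^{1/8}$ is maintained. In the $j$-th step, each of $r$, $V$ and $\eta$ changes by at most $Cp_j^{1/32}$. Moreover $\sum_jp_j^{1/32}\leq2p_*^{1/32}$, independently of $J$. We therefore reach a manifold in
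$$\cS\big(2,\ p_*^{1/8},\ \tfrac32,\ p_*,\ b/32\big).$$
Apply Proposition \ref{improve} once more, with $d=d_*$ and $w=w_*$. The result has bounds $(\tau_n/2,1,\beta)$, with $\beta\geq b$ on $Q_{L/2}$ and $\beta\geq-b/8$ on $\Sigma$. This contradicts Proposition \ref{large}.
\end{proof}

\subsection{Upper bounds for scalar curvature}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling, assume $r=1$. Suppose that there are $(\Omega_k,g_k)$ as in the theorem with $\min R_{g_k}\to\infty$. Passing to orientation covers, we may assume that they are oriented. Passing to a subsequence, we may assume that the boundary metrics $\gamma_k$ converge locally uniformly on $B_1$ to a metric $\gamma_\infty$.

Let $B'\Subset B''\Subset B_1$ be concentric balls. Fix cutoffs $\chi_\pm$ with disjoint supports and radial in the chart, such that $\chi_+=1$ on $B'$ and $\chi_-=1$ on $\partial\Omega_k\setminus B''$. With $e_k=(k\operatorname{vol}\Omega_k)^{-1}$, solve
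$$\dv X_k=v_k\ \text{ in }\Omega_k,\qquad X_k=\frac{\nabla v_k}{\sqrt{e_k^2+|\nabla v_k|^2}},$$
$$\langle X_k,\nu\rangle=\omega_k:=\tfrac12\chi_+(1-v_k)-\tfrac12\chi_-v_k\ \text{ on }\partial\Omega_k .$$
This is \eqref{cap} for $v_k/e_k$, with the angle suitably extended outside the range $0\leq v_k\leq1$. So there is a smooth solution with $0\leq v_k\leq1$. By the divergence theorem,
\begin{equation}\label{calib}
\int_{\partial\Omega_k}\phi\,\omega_k\leq\int_{\Omega_k}(|\nabla\phi|+|\phi|)\qquad\text{for all Lipschitz }\phi .
\end{equation}
Let $\Phi_k=\int\omega_k^+$.

\textbf{Case 1:} $\Phi_k\to0$ for every pair $B'\Subset B''$.

Testing the equation with $1$ and with $v_k$ gives
$$\int_{\Omega_k}v_k+\int_{\partial\Omega_k}\omega_k^-=\Phi_k,\qquad\int_{\Omega_k}|\nabla v_k|\leq\Phi_k+\frac1k .$$
Hence $\limsup\mathcal N_k(1_{B'})\leq C(n,\Lambda)|B''\setminus B'|$. As $B''$ is arbitrary, $\mathcal N_k(1_{B'})\to0$. Indicator functions of balls span a dense subspace of $L^1(B_1)$. So $\mathcal N_k\to0$ uniformly on compact subsets of $L^1(B_1)$.

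Make a linear change of coordinates so that $\gamma_\infty(0)=\gamma_E$. Dilate the metrics and the coordinates by factors $\ell_k\to\infty$, and put $L_k=\sqrt{\ell_k}$. By a diagonal argument, if $\ell_k$ grows slowly enough then all hypotheses of Proposition \ref{collapse} hold. This is a contradiction.

\textbf{Case 2:} For some pair, $\Phi_k$ is bounded away from $0$ along a subsequence.

A further subsequence of $\omega_k^+$ converges weakly-$*$ in $L^\infty(B_1)$ to some $\omega_\infty\neq0$. Let $x_0\in\supp\chi_+$ be a Lebesgue point with $\omega_\infty(x_0)>0$. Put $c_0=\omega_\infty(x_0)/2$, and take $\lambda$ and $L$ from Proposition \ref{flux}.

Center the coordinates at $x_0$, normalize $\gamma_\infty(x_0)=\gamma_E$, and dilate by a large fixed factor. For large $k$, the metric $\gamma_k$ is then $C^1$-close to $\gamma_E$ on $Q_L$. The function $\omega_k$ is nonnegative on $Q_L$. Its average on each cube in $Q_L$ with side in $[\lambda,2\lambda]$ is at least $c_0$. The sets $Q_L\cup\supp\chi_+$ and $\supp\chi_-$ are now far apart, so a function $\varsigma$ with the required properties exists. Inequality \eqref{calib} persists when the metric is scaled up, and $R\geq3$ for large $k$. This contradicts Proposition \ref{flux}.
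\end{proof}

\begin{proof}[Proof of Corollaries \ref{theta} and \ref{minimal}]
Every Riemannian manifold contains a $2$-regular ball. This gives the upper bounds in Corollary \ref{theta}, and the lower bound is from \cite{BMN}.

For Corollary \ref{minimal}, cut $N$ open along $\Sigma$. The boundary of the resulting manifold is minimal and is a double cover of $\Sigma$, so every ball in $\Sigma$ lifts to it. Now apply Theorem \ref{main}. In the hyperbolic case, the Margulis lemma provides an embedded ball of dimensional radius.
\end{proof}

\subsection{Fill-ins with negative mean curvature}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\iota$ be the involution, and let $K>0$. On $\Sigma\times[-\varepsilon,\varepsilon]$ take the metric
$$dt^2+\big(1+K(\varepsilon^2-t^2)\big)^2\gamma .$$
Let $\Omega$ be the quotient by the free isometry $(x,t)\mapsto(\iota x,-t)$. (It is orientable when $\Sigma$ is oriented and $\iota$ reverses the orientation.) Its boundary is isometric to $(\Sigma,\gamma)$ and has mean curvature $-2mK\varepsilon$. Its scalar curvature converges uniformly to $R_\gamma+4mK$ as $\varepsilon\to0$.

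For small $\varepsilon$ we have $H\leq-2mK\varepsilon$. The monotonicity of $\theta$ \cite[Theorem 1.6]{SWWZ} then gives $\theta(\Sigma,\gamma,H)\geq\min R_\gamma+4mK-1$. Since $K$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Baer} C. B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.
\bibitem{Bi} Y. Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.
\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem{BMN} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).
\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.
\bibitem{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).
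\bibitem{CEM} J. Corvino, M. Eichmair and P. Miao, \emph{Deformation of scalar curvature and volume}, Math. Ann. 357 (2013).
\bibitem{FHH} G. Frenck, B. Hanke and S. Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.
\bibitem{Gromov} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.
\bibitem{HW} F. Hang and X. Wang, \emph{Rigidity theorems for compact manifolds with boundary and positive Ricci curvature}, J. Geom. Anal. 19 (2009).
\bibitem{Kor} N. Korevaar, \emph{Maximum principle gradient estimates for the capillary problem}, Comm. Partial Differential Equations 13 (1988).
\bibitem{Lie} G. Lieberman, \emph{The conormal derivative problem for elliptic equations of variational type}, J. Differential Equations 49 (1983).
\bibitem{LW} J. Lira and G. Wanderley, \emph{Existence of nonparametric solutions for a capillary problem in warped products}, Pacific J. Math. 269 (2014).
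\bibitem{Miao1} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).
\bibitem{Miao2} P. Miao, \emph{Nonexistence of NNSC fill-ins with large mean curvature}, Proc. Amer. Math. Soc. 149 (2021).
\bibitem{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026.
\bibitem{Ahat} \emph{Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.
\bibitem{SY1} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem{SY2} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. 79 (1981).
\bibitem{SWW} Y. Shi, W. Wang and G. Wei, \emph{Total mean curvature of the boundary and nonnegative scalar curvature fill-ins}, J. Reine Angew. Math. 784 (2022).
\bibitem{SWWZ} Y. Shi, W. Wang, G. Wei and J. Zhu, \emph{On the fill-in of nonnegative scalar curvature metrics}, Math. Ann. 379 (2021); arXiv:1907.12173.
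\bibitem{WZ} G. Wang and Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.
\bibitem{WY} M.-T. Wang and S.-T. Yau, \emph{Isometric embeddings into the Minkowski space and new quasi-local mass}, Comm. Math. Phys. 288 (2009).
\bibitem{ZZ} Y. Zhang and B. Zhao, \emph{Scalar curvature rigidity of small spherical caps with arbitrary fill-ins}, arXiv:2610.18413.
\end{thebibliography}

\end{document}
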